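\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\MM}{\mathbb M}
\newcommand{\M}{\mathcal M}\newcommand{\Kir}{\mathcal C}\newcommand{\OO}{\mathcal O}
\newcommand{\B}{\mathcal B}\newcommand{\K}{\mathcal K}\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}\newcommand{\LL}{\mathcal L}\newcommand{\E}{\mathcal E}
\newcommand{\g}{\mathfrak g}\newcommand{\te}{\mathfrak t}\newcommand{\ii}{\mathfrak i}
\newcommand{\nn}{\mathfrak n}\newcommand{\ee}{\mathfrak e}\newcommand{\mm}{\mathfrak m}
\newcommand{\RR}{\mathbf R}\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Kos}{\mathrm{Kos}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Res}{Res}
\newtheorem{thm}{Theorem}[section]
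\newtheorem{prop}[thm]{Proposition}\newtheorem{lem}[thm]{Lemma}\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}

\title{Medium algebras, Lagrangian closures and a classical limit of geometric Satake}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Hausel proposed that medium algebras describe the Hitchin map on Lagrangian closures of upward flows, and that these closures support the mirrors of universal bundles. Such a description was available for minuscule coweights. We obtain it for every semisimple group and every dominant coweight whose fixed point is stable. The ring of functions on the Hecke parametrisation of the Lagrangian closure is the medium algebra, pulled back to the Hitchin base. The closure carries a canonical Cohen--Macaulay sheaf whose direct image is the irreducible representation of the dual group, and whose endomorphisms form the Kirillov algebra. These sheaves come from Cohen--Macaulay Hecke kernels, which we construct for all representations of the dual group. The main tool is a vanishing theorem for differential forms on affine Bott--Samelson varieties.
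\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Medium algebras and the Hitchin system}
Let $G$ be a connected semisimple complex group with Langlands dual $\check G$. Let $\lambda$ be a dominant coweight of $G$, and $V^\lambda$ the corresponding irreducible $\check G$-module. Two algebras over $R=\C[\g]^G$ are attached to $\lambda$. One is the Kirillov algebra $\Kir^\lambda=(\C[\check\g^*]\otimes\End V^\lambda)^{\check G}$. The other is a central subalgebra $\M^\lambda\subseteq\Kir^\lambda$, the \emph{medium algebra} of \cite{Ha24}. It is isomorphic to the equivariant cohomology $H_G^*(\Gr^{\le\lambda})$ of an affine Schubert variety, and Elkner \cite{El} used this to study its automorphisms. This article is about the question on Higgs bundles from which medium algebras arose.

Let $\MM$ be the moduli space of polystable $G$-Higgs bundles on a curve $C$ of genus $g_C\ge2$, with Hitchin map $h\colon\MM\to\A$. Fix $c\in C$. Evaluation at $c$ gives a map $\A\to\Spec R$. A Hecke transformation of type $\lambda$ at $c$ turns the nilpotent point of the Hitchin section into a $\C^\times$-fixed Higgs bundle $\E_\lambda$. When $\E_\lambda$ is stable, the points flowing to it form a Lagrangian affine space $W^+_\lambda$, its \emph{upward flow}.

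For minuscule $\lambda$ this Lagrangian is closed, and
\begin{equation}\label{eq:minuscule}
W_\lambda^+\cong\A\times_{\Spec R}\Spec\M^\lambda ;
\end{equation}
see \cite{HH,Ha22} and \cite[\S6]{El}. For all other $\lambda$ it is not closed \cite{HH,Go}. Hausel therefore introduced the \emph{Lagrangian closure} $\LL_\lambda$, the smallest closed union of upward flows containing $W_\lambda^+$. In his ICM address \cite[\S\S3.3--3.4]{Ha22} he sketched two expectations, as steps towards a classical limit of the geometric Satake equivalence.
\begin{enumerate}
\item The Hitchin map on $\LL_\lambda$ should be governed by $H_G^*(\Gr^{\le\lambda})$.
\item A Hecke operator should turn the structure sheaf of the Hitchin section into a sheaf on $\LL_\lambda$, mirror to the universal $\check G$-bundle at $c$ in the representation $V^\lambda$.
\end{enumerate}
The first is recorded in \cite[\S6]{El} as open, with even its correct form unclear. There are two obstacles. The Hitchin map on $\LL_\lambda$ is not finite, so \eqref{eq:minuscule} cannot extend literally. Moreover, the Hecke correspondence is singular and reducible, so one has to say which sheaf on it defines the Hecke operator.

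\subsection{Main results}
Let $\X^\lambda\subseteq\A\times\Gr^{\le\lambda}$ be the reduced variety of Hecke transformations of the Hitchin section at $c$ of type at most $\lambda$.

\begin{introthm}[See Theorem \ref{thm:closure}]\label{A}
Suppose that $\E_\lambda$ is stable.
\begin{enumerate}
\item[(i)] We have $\LL_\lambda=\bigsqcup_{\mu\le\lambda}W_\mu^+$, with $\mu$ dominant. Hecke transformation defines a finite bijection $\X^\lambda\to\LL_\lambda$. It is an isomorphism if $\langle\alpha,\lambda\rangle<2g_C-2$ for all roots $\alpha$.
\item[(ii)] The ring of regular functions on $\X^\lambda$ is $\M^\lambda\otimes_R\C[\A]$. In particular, its fibre over $0\in\A$, the multiplicity algebra, is $H^*(\Gr^{\le\lambda})$.
\item[(iii)] The resulting map $\X^\lambda\to\A\times_{\Spec R}\Spec\M^\lambda$ is an isomorphism away from a subset of codimension at least two in $\A$. It is an isomorphism everywhere if and only if $\lambda$ is minuscule.
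\end{enumerate}
\end{introthm}

Thus \eqref{eq:minuscule} holds in general after affinisation. The inequality in (i) holds for all minuscule $\lambda$, and for any given $\lambda$ in large genus. Outside that range we regard $\X^\lambda$ as the scheme structure of the Lagrangian closure.

For the second expectation, put $\Kir(V,V')=(\C[\check\g^*]\otimes\Hom(V,V'))^{\check G}$. Call a $\check G$-module \emph{stable} if $\E_\lambda$ is stable for each of its highest weights $\lambda$.

\begin{introthm}[See Theorem \ref{thm:mirror}]\label{B}
To each stable $\check G$-module $V$ there is canonically attached a Cohen--Macaulay sheaf $\F_V$ on $\MM$ with the following properties.
\begin{enumerate}
\item[(i)] The support of $\F_{V^\lambda}$ is $\LL_\lambda$, and its rank along $W_\mu^+$ is the weight multiplicity $\dim V^\lambda_\mu$.
\item[(ii)] $\RR h_*\F_V\cong V\otimes\OO_\A$.
\item[(iii)] $\Hom(\F_V,\F_{V'})\cong\Kir(V,V')\otimes_R\C[\A]$, compatibly with composition. In particular, $\End(\F_{V^\lambda})\cong\Kir^\lambda\otimes_R\C[\A]$.
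\end{enumerate}
\end{introthm}

These are the properties predicted for the mirror of the universal bundle $\mathbb E_c^V$. Part (i) matches the duality of general Hitchin fibres \cite{DP}. Part (ii) matches the restriction of $\mathbb E^V_c$ to the dual Hitchin section. Part (iii) matches the maps $\mathbb E^V_c\to\mathbb E^{V'}_c$ obtained by evaluating elements of $\Kir(V,V')$ on the Higgs field.

Theorem \ref{B} is a specialisation of a local result which involves no curve and no stability condition. Consider the pairs $(\gamma,x)\in\g[[z]]\times\Gr$ such that $\gamma$ fixes $x$. They form the local model of the Hecke correspondence for Higgs bundles.

\begin{introthm}[See Theorem \ref{thm:local}]\label{C}
Every $\check G$-module $V$ determines an equivariant Cohen--Macaulay sheaf $\K_V$ on this correspondence. Its derived direct image to $\g[[z]]$ is $V\otimes\OO$, and
\[
\Hom(\K_V,\K_{V'})\cong\Kir(V,V')\otimes_R\C[\g[[z]]].
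\]
If $V$ is a tensor product of minuscule representations, then $\K_V$ is the usual kernel of the iterated Hecke correspondence.
\end{introthm}

The statement about direct images is the eigensheaf property of the structure sheaf, a classical counterpart of the theorem of Beilinson and Drinfeld \cite{BD} on global sections at the critical level. All of the above rests on the following.

\begin{introthm}[See Theorem \ref{thm:vanishing}]\label{D}
Let $\pi\colon Y\to\Fl$ be the Bott--Samelson map of any word in the simple affine reflections. Then $\RR^q\pi_*\Omega^p_Y=0$ for $q>p$.
\end{introthm}

\subsection{Comments on methods}
We replace $\Gr^{\le\lambda}$ by a smooth variety $Y$ mapping onto it, and consider the Koszul complex of the vector field defined by $\gamma$ on $Y$. Its hypercohomology is the equivariant cohomology of $Y$. This idea is due to Carrell and Lieberman \cite{CL}, and was developed by Hausel and Rychlewicz \cite{HR}. In our setting the zeros need not be isolated, and the Koszul complex need not be a resolution. Nevertheless, Theorem \ref{D} and duality show that its direct image to $\Gr$ is a Cohen--Macaulay sheaf.

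Theorem \ref{D} resembles the vanishing theorems of Broer \cite{Bro} and Brion \cite{Bri} for homogeneous and log homogeneous varieties. To prove it, we find one complex on $Y$ with two presentations, through the logarithmic tangent bundle and through the logarithmic cotangent bundle. Comparing them converts Akizuki--Nakano vanishing, in the range $p+q>\dim Y$, into vanishing in the range $q>p$.

Finally, we show that taking global sections is fully faithful on these sheaves. This allows us to split off the summand belonging to intersection cohomology, as in Soergel's theory \cite{So}.

\subsection{Related work and remaining questions}
For $\mathrm{GL}_n$, the decomposition of $\LL_\lambda$ into upward flows appears in \cite[\S3.3]{Ha22}. Hecke transformations of upward flows for general $G$ were studied by Gonz\'alez \cite{Go}. Fourier--Mukai transforms of very stable upward flows for $\mathrm{GL}_n$ were computed in \cite{HH,Fa}. The closest precedents for Theorem \ref{C} are the Cohen--Macaulay kernels of Bezrukavnikov and Riche \cite{BR} on the finite Steinberg variety, and the Cohen--Macaulay theorems of Haiman \cite{Hai} and Ginzburg \cite{Gi12}. Coherent sheaves on our local model also occur in \cite{CW}. For recent progress on the Dolbeault Langlands correspondence in type A, see \cite{To}.

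Three things are not proved here. We do not construct a global mirror functor, so the word ``mirror'' refers to the properties in Theorem \ref{B}. We do not compare $\K_{V^\lambda}$ with the associated graded of the intersection cohomology Hodge module. Lastly, if $V^\lambda$ has no weight multiplicities, one expects $\F_{V^\lambda}$ to be the structure sheaf of $\X^\lambda$; we check this only in the case proposed in \cite[\S8.2]{HH} (Example \ref{ex}).

\subsection{Structure of the article}
\S\ref{sec:prelim} collects the results we quote. Theorem \ref{D} is proved in \S\ref{sec:vanishing}. In \S\ref{sec:fixed} we construct the sheaves and compute rings of functions, and in \S\ref{sec:local} we prove Theorem \ref{C}. Theorems \ref{A} and \ref{B} are proved in \S\ref{sec:higgs}, where we also extend \cite[Thm.\,6.1]{El} on automorphisms beyond minuscule coweights.

\subsection{Conventions}
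Varieties are complex, reduced and possibly reducible. Cohomology has complex coefficients, and representations are finite-dimensional. The zero coweight counts as minuscule. For an $R$-module $A$ and an affine scheme $S$ over $R$, we write $A_S=A\otimes_R\C[S]$.

\section{Preliminaries and setting}\label{sec:prelim}

\subsection{Affine flag varieties}
Our references are \cite{Ku,MV}. Fix $T\subset B\subset G$, with Weyl group $W$, unipotent radical $N\subset B$ and opposite $N^-$. Put $O=\C[[z]]$ and $F=\C((z))$. Let $I\subset L^+G\subset LG$ be the Iwahori subgroup defined by $B$. All parahoric subgroups $P$ are assumed to contain $I$. We write $\Fl_P=LG/P$, $\Fl=\Fl_I$ and $\Gr=\Fl_{L^+G}$, with base points $o$.

For $Q\subset P$, the map $\Fl_Q\to\Fl_P$ is a Zariski-locally trivial bundle of partial flag varieties. Right multiplication by an element $\omega$ normalising $I$ gives an isomorphism $\Fl_P\to\Fl_{\omega^{-1}P\omega}$, which we call a \emph{translation}. An $L^+G$-stable projective subvariety of $\Fl_P$ has finitely many orbits, and each orbit contains a $T$-fixed point.

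We write $\Gr^\mu=L^+G\cdot z^\mu$, $\Sigma^\mu_+=N(F)z^\mu$ and $\Sigma_-^\mu=N^-(F)z^\mu$. The last two consist of the points flowing to $z^\mu$ under $\check\rho(t)$ as $t\to0$ and $t\to\infty$, respectively. They meet only in $z^\mu$. For dominant $\mu\le\lambda$, the variety $\Sigma_-^\mu\cap\Gr^{\le\lambda}$ is affine of dimension $\langle\rho,\lambda-\mu\rangle$.

\subsection{Medium algebras}
We identify $R=\C[\te]^W=\C[\check\g^*]^{\check G}=H_G^*(\mathrm{pt})$, and choose homogeneous generators $\chi_1,\dots,\chi_r$. The differential $d\chi_i\colon\check\g^*\to\check\g$ defines an element $M_i\in\Kir(V,V)$ for every $V$. Let $\M=R[M_1,\dots,M_r]$ be the polynomial ring. Then $\M^\lambda$ is the image of $\M$ in $\Kir^\lambda$. Restriction to a Kostant slice in $\check\g^*$ makes $R\otimes V$ an $\M$-module.

\begin{thm}[{\cite{BF,Gi08,Ha24}; see \cite[\S\S2.8.5, 3.2]{El}}]\label{thm:quoted}\leavevmode
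\begin{enumerate}
\item[(i)] There are compatible isomorphisms $\M^\lambda\cong H_G^*(\Gr^{\le\lambda})$. The restriction of $M_i$ to $z^\mu$ is the function $\tau\mapsto d\chi_i(\tau)(\mu)$ on $\te$.
\item[(ii)] $IH_G^*(\Gr^{\le\lambda})\cong R\otimes V^\lambda$ as $\M$-modules.
\item[(iii)] $\Kir(V,V')\cong\Hom_\M(R\otimes V,R\otimes V')$.
\end{enumerate}
\end{thm}
Part (iii) is the description of $\Kir(V,V')$ as the maps over the Kostant slice that commute with the universal centraliser. One uses that this group scheme is smooth, has connected generic fibre, and has Lie algebra spanned by the $d\chi_i$.

Recall also that the $d\chi_i(\tau)$ span $\te^*$ when $\tau\in\te$ is regular. Over such a point, the joint eigenspaces of the $M_i$ are therefore the weight spaces of $V$.

\subsection{Higgs bundles}\label{subsec:higgs}
We follow \cite{HH,Go}. Let $(e,2\check\rho,f)$ be a principal $\mathfrak{sl}_2$-triple, with $f$ a sum of negative simple root vectors, and put $\mathfrak s=f+\g^e$. Let $E_0$ be the $G$-bundle induced from a square root of $K_C$ by $2\check\rho$. Its adjoint bundle is $\bigoplus_j\g_j\otimes K_C^j$, where $\g_j$ is the part of height $j$. The Hitchin section consists of Higgs bundles $(E_0,\phi_a)$, $a\in\A$, with $\phi_a$ taking values in $\mathfrak s$.

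Choose a coordinate $z$ at $c$ and a compatible trivialisation of $K_C^{1/2}$. Then $\phi_a$ expands to an element $\gamma_a\in\mathfrak s(O)$. The map $a\mapsto\gamma_a(0)$ is a surjection of affine spaces $\A\to\mathfrak s\cong\Spec R$ given by linear forms, so it is flat. The $\C^\times$-action on $\A$ satisfies $\gamma_{t\cdot a}=t\Ad_{\check\rho(t)}\gamma_a$.

A Higgs bundle is \emph{simple} if its automorphism group is the centre of $G$. Being stable and simple is an open condition in families. At such a point $\MM$ is smooth, and its tangent space is the space of first-order deformations. The upward flow of a stable and simple fixed point is locally closed in $\MM$, and is an affine space of dimension $\dim\A$ \cite[Props.\,2.1, 2.10]{HH}.

\section{A vanishing theorem for Bott--Samelson varieties}\label{sec:vanishing}

Let $P_1,\dots,P_n$ be any sequence of minimal parahoric subgroups. Its Bott--Samelson variety $Y$ consists of the tuples $(x_0,\dots,x_n)\in\Fl^{n+1}$ such that $x_0=o$ and such that $x_{k-1},x_k$ have the same image in $\Fl_{P_k}$. It is an iterated $\mathbb P^1$-bundle, with the map $\pi=x_n$ to $\Fl$.

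The divisor $D_k=\{x_{k-1}=x_k\}$ is the Bott--Samelson variety of the sequence with $P_k$ omitted. The sum $D=\sum D_k$ has simple normal crossings, and $Y\setminus D\cong\C^n$. Put $\Theta=T_Y(-\log D)$. By \cite[Prop.\,8.1.2]{Ku}, the line bundle $\det\Theta=\omega_Y(D)^{-1}$ is pulled back along $\pi$.

\begin{thm}\label{thm:vanishing}
For $q>p$ we have $\RR^q\pi_*\Omega^p_Y(\log D)=0$ and $\RR^q\pi_*\Omega_Y^p=0$.
\end{thm}

We need two lemmas. The first is a standard form of Akizuki--Nakano vanishing.

\begin{lem}\label{lem:AN}
Let $Y$ be any smooth projective variety of dimension $n$, and $D$ a simple normal crossings divisor with affine complement. If $L$ is a globally generated line bundle, then $H^q(Y,\Omega^p_Y(\log D)\otimes L)=0$ for $p+q>n$.
\end{lem}
\begin{proof}
Take a general $A\in|L|$, possibly empty, and consider
\[
0\to\Omega_Y^p(\log(D+A))\to\Omega^p_Y(\log D)\otimes L\to\Omega_A^p(\log D|_A)\otimes L\to0 .
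\]
The variety $Y\setminus(D\cup A)$ is affine, so it has no cohomology above degree $n$. By the degeneration of the logarithmic Hodge spectral sequence \cite{De}, the left term has no $H^q$ for $p+q>n$. The same holds for the right term by induction on $n$.
\end{proof}

\begin{lem}\label{lem:two}
On a Bott--Samelson variety there is a two-term complex of vector bundles with surjective quasi-isomorphisms to two complexes of the form
\[
[\nn_0\to\Theta]\qquad\text{and}\qquad[\nn_n\to\Theta^*].
\]
Here $\nn_0$ is a trivial bundle, and $\nn_n$ is pulled back from $\pi(Y)$.
\end{lem}
\begin{proof}
For $m\gg0$, give $\mathbb V=z^{1-m}\g(O)/z^m\g(O)$ the nondegenerate form $\Res\kappa(a,b)\,dz/z$, where $\kappa$ is the Killing form. We view all lattices below as subbundles of the trivial bundle $\mathbb V$ on $Y$. Let $\ii_k$ be the Lie algebra of the stabiliser of $x_k$. Then $\nn_k=\ii_k^\perp$ is its pronilpotent radical.

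\emph{Step 1: rank one.} Let $\mathfrak p_k\supset\ii_{k-1},\ii_k$ be the parahoric algebra of the $k$-th step. At each point of $Y$ we have $\mathfrak p_k/\mathfrak p_k^\perp=\mathfrak z\oplus\mathfrak{sl}_2$, with $\mathfrak z$ central. Identify $\mathfrak{sl}_2$ with $\Sym^2\C^2$, and $x_{k-1},x_k$ with lines spanned by $v,v'\in\C^2$. The images of $\ii_{k-1}$ and $\ii_k$ are $\mathfrak z\oplus v\C^2$ and $\mathfrak z\oplus v'\C^2$. On them we have the eigenvalue functionals $\epsilon(vu)=v\wedge u$ and $\epsilon'(v'u)=v'\wedge u$. Define two vector bundles:
\begin{itemize}
\item $\ee_k\subset\mathfrak p_k$ is the preimage of $\mathfrak z\oplus\C vv'$. It has corank one in both $\ii_{k-1}$ and $\ii_k$.
\item $\mm_k\subset\ii_{k-1}\oplus\ii_k$ consists of the pairs $(a,b)$ with equal $\mathfrak z$-components and with $\epsilon(a)=-\epsilon'(b)$. It is the preimage of the graph of an isomorphism $\ii_{k-1}/\nn_{k-1}\cong\ii_k/\nn_k$.
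\end{itemize}
We claim that the diagonal and the difference give an exact sequence
\begin{equation}\label{eq:rankone}
0\to\ee_k\to\mm_k\to\ee_k^\perp\to0 .
\end{equation}
Since $\epsilon(vv')=-\epsilon'(vv')$, the diagonal of $\ee_k$ lies in $\mm_k$. The invariant form on $v\C^2$ is a constant times $\epsilon\otimes\epsilon$, and similarly for $v'$. So $a-b$ is orthogonal to $vv'$ for $(a,b)\in\mm_k$, and hence lies in $\ee_k^\perp$.

If $x_{k-1}\ne x_k$, the space $(vv')^\perp$ is spanned by $v^2$ and $v'^2$, which are in the image. If $x_{k-1}=x_k$, it equals $v\C^2$, and $(a,-a)$ maps to $2a$. Thus the difference map is surjective on each fibre. Exactness follows because $\mm_k$ has rank $\dim\mathbb V$.

\emph{Step 2: the logarithmic tangent bundle.} The stabiliser of $x_k$ acts on the tail $(x_{k+1},\dots,x_n)$ and preserves $D$. This gives maps $\ii_k\to\Theta$. We claim that
\begin{equation}\label{eq:Theta}
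0\to\bigoplus_{k=1}^n\ee_k\xrightarrow{\ \delta\ }\bigoplus_{k=0}^{n-1}\ii_k\to\Theta\to0,
\qquad\delta(y)_k=y_{k+1}-y_k,\quad y_0=0,
\end{equation}
is exact. The bundle $\Theta$ is filtered by the relative logarithmic tangent bundles of the $n$ projective lines. The $k$-th of these is a quotient of $\ii_{k-1}$, with kernel $\ee_k$. So the right map is surjective. An element of $\ee_k$ fixes $x_{k-1}$ and $x_k$, and it induces the same tangent vector whether viewed in $\ii_{k-1}$ or in $\ii_k$. So the composite vanishes. Finally, $\delta$ is triangular and embeds a subbundle of corank $n$.

\emph{Step 3: the complex.} Consider
\[
\partial\colon\bigoplus_{k=0}^n\nn_k\to\mathcal W:=\bigoplus_{k=1}^n\ee_k^\perp,\qquad\partial(\nu)_k=\nu_{k-1}-\nu_k .
\]
By triangularity, $\partial$ embeds both $\bigoplus_{k<n}\nn_k$ and $\bigoplus_{k>0}\nn_k$ as subbundles. Call the cokernels $Q'$ and $Q''$. The complex maps surjectively and quasi-isomorphically to $[\nn_n\to Q']$ and to $[\nn_0\to Q'']$. It remains to identify $Q'$ and $Q''$.

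By \eqref{eq:Theta}, the bundle $\Theta^*$ consists of the $\eta\in\bigoplus_{k<n}\mathbb V/\nn_k$ with $\eta_{k-1}-\eta_k\in\ee_k^\perp$ for $1\le k\le n$, where $\eta_n=0$. The automorphism $\eta\mapsto(\eta_{k-1}-\eta_k)_k$ of $\mathbb V^n$ identifies this with $Q'$.

For $Q''$, write elements of $\bigoplus_{k=1}^n\mm_k$ as $(a_k,b_k)_k$, put $b_0=0$, and define
\begin{align*}
\sigma_1&\colon\bigoplus\mm_k\to\bigoplus_{k=0}^{n-1}\ii_k,&(a_k,b_k)_k&\mapsto(a_{k+1}-b_k)_k,\\
\sigma_2&\colon\bigoplus\mm_k\to\mathcal W,&(a_k,b_k)_k&\mapsto(a_k-b_k)_k .
\end{align*}
The map $\sigma_1$ is surjective by triangularity. On its kernel $a_1=0$, so $a_2=b_1\in\nn_1$, so $a_3=b_2\in\nn_2$, and so on. Hence $\ker\sigma_1\cong\bigoplus_{k>0}\nn_k$, and $\sigma_2$ restricts to $\partial$ there. By \eqref{eq:rankone}, the map $\sigma_2$ is surjective with kernel $\bigoplus\ee_k$, and $\sigma_1$ restricts to $\delta$ there. So $\Theta$ and $Q''$ are both the quotient of $\bigoplus\mm_k$ by $\ker\sigma_1+\ker\sigma_2$.
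\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Apply Lemma \ref{lem:AN} to pullbacks of very ample line bundles. By Serre vanishing, $\RR^q\pi_*\Omega^j_Y(\log D)=0$ for $j+q>n$. Since $\wedge^p\Theta=\Omega_Y^{n-p}(\log D)\otimes\det\Theta$, the projection formula gives
\begin{equation}\label{eq:polyvectors}
\RR^q\pi_*\wedge^p\Theta=0\qquad(q>p).
\end{equation}

Dualise Lemma \ref{lem:two} and take $p$-th symmetric powers. The following complexes, in degrees $-p,\dots,0$, are then quasi-isomorphic:
\begin{align*}
&\wedge^p\Theta\to\wedge^{p-1}\Theta\otimes\nn_n^*\to\dots\to\Sym^p\nn_n^*,\\
&\Omega^p_Y(\log D)\to\Omega_Y^{p-1}(\log D)\otimes\nn_0^*\to\dots\to\Sym^p\nn_0^* .
\end{align*}
By \eqref{eq:polyvectors} and the projection formula, the direct image of the first lies in degrees $\le0$. Hence so does that of the second. By induction on $p$, the same holds for the subcomplex obtained from the second by deleting its leftmost term. It therefore holds for the quotient $\Omega_Y^p(\log D)[p]$, which is the first assertion.

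Now let $D'$ be a sum of some of the $D_j$, and $D_k$ a component not in $D'$. In the residue sequence
\[
0\to\Omega_Y^p(\log D')\to\Omega^p_Y(\log(D'+D_k))\to\Omega^{p-1}_{D_k}(\log D'|_{D_k})\to0,
\]
the vanishing for the last two terms implies it for the first. Induction on $n$ and descending induction on $D'$ give the second assertion.
\end{proof}

\section{Fixed loci and Cohen--Macaulay sheaves}\label{sec:fixed}

\subsection{Towers}
\begin{defn}
A \emph{tower} is an $L^+G$-equivariant map $\pi\colon Y\to\Fl_P$ obtained from $\{o\}\to\Gr$ by finitely many of the following moves:
\begin{itemize}
\item for $Q\subset P$, pass to $Y^\uparrow=Y\times_{\Fl_P}\Fl_Q\to\Fl_Q$;
\item for $P\subset P'$, compose with $\Fl_P\to\Fl_{P'}$, writing $Y^\downarrow$ for the result;
\item compose with a translation.
\end{itemize}
\end{defn}

A tower is an iterated bundle of partial flag varieties. So it is smooth and projective, its cohomology is of Hodge type $(p,p)$, and it is equivariantly formal. Its cohomology is generated by Chern characters of $L^+G$-equivariant vector bundles. The set $Y^T$ is finite, and the tangent weights at its points are roots of $G$.

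Every $\Gr^{\le\lambda}$ is the image of a tower, as one sees from a reduced expression in the extended affine Weyl group. Convolution products of minuscule orbits are towers.

\begin{cor}\label{cor:towers}
For every tower, $\RR^q\pi_*\Omega_Y^p=0$ for $q>p$.
\end{cor}
\begin{proof}
There is a birational map $b\colon\widetilde Y\to Y$ from a Bott--Samelson variety such that $\pi b$ is the Bott--Samelson map, followed by a translation and the projection to $\Fl_P$. This follows by induction on the moves: for $Y^\uparrow$, append a reduced word for the open cell of $P/Q$. Pullback and trace make $\Omega^p_Y$ a direct summand of $\RR b_*\Omega^p_{\widetilde Y}$. So Theorem \ref{thm:vanishing} settles the case $P=I$.

In general, form $Y^\uparrow$ with $Q=I$. Locally on $\pi(Y)$, its structure map is $\pi\times\mathrm{id}_{P/I}$. The sheaf $\Omega^p_Y\boxtimes\OO_{P/I}$ is then a summand of $\Omega^p_{Y^\uparrow}$, and the claim follows.
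\end{proof}

\subsection{Fixed loci}
Put $G_\ell=G(O/z^\ell)$, with Lie algebra $\g_\ell$. We take $\ell$ large for the finitely many varieties occurring in any argument. Increasing $\ell$ is a faithfully flat base change and affects none of our statements.

A \emph{base} is an affine space $S$ with a morphism $s\mapsto\gamma_s$ to $\g_\ell$ such that $S\to\g\to\Spec R$ is flat. The examples we need are $\g_\ell$ and $\A$. Let $S^\circ\subseteq S$ be the dense open set where $\gamma_s(0)$ is regular semisimple.

Let $X$ be a tower or an $L^+G$-stable projective subvariety of $\Fl_P$. We write $Z_S(X)\subseteq S\times X$ for the reduced variety of pairs $(s,x)$ such that the vector field of $\gamma_s$ vanishes at $x$.

An element of $\g_\ell^\circ$ is conjugate to some $\gamma\in\te(O/z^\ell)$, unique up to $W$. The zeros of such a $\gamma$ are exactly the points of $X^T$. Indeed, they are zeros of its semisimple part $\gamma(0)$, and the connected group $T(O/z^\ell)$ fixes the finite set $X^T$. So $Z_S(X)$ restricts over $S^\circ$ to the finite \'etale cover attached to the $W$-set $X^T$. On a tower these zeros are nondegenerate. The localisation theorem gives
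\begin{equation}\label{eq:generic}
\C\big[Z_S(X)|_{S^\circ}\big]\cong H_G^*(X)_{S^\circ},
\end{equation}
where a class $\xi$ takes the value $\xi|_x(\gamma(0))$ at $(\gamma,x)$.

\begin{defn}
A base $S$ is \emph{good} for $X\subset\Fl_P$ if $Z_S(X)|_{S^\circ}$ is dense in $Z_S(X)$.
\end{defn}

The base $\g_\ell$ is good for every such $X$. Indeed, the part of $Z_{\g_\ell}(X)$ over an orbit is a vector bundle, hence irreducible. It meets the locus over $\g_\ell^\circ$ because the orbit has a $T$-fixed point.

If $S$ is good, then $Z_S(X)$ has pure dimension $\dim S$. The positive-dimensional components of the fibres of $Z_S(X)\to S$ then sweep out a closed set of dimension at most $\dim S-1$. Hence
\begin{equation}\label{eq:finite}
Z_S(X)\to S\text{ is finite over an open set }U\text{ with }\operatorname{codim}(S\setminus U)\ge2 .
\end{equation}

\subsection{The sheaves}
For a tower $Y$, let $\Kos_Y$ be the Koszul complex on $S\times Y$ with $\OO_S\boxtimes\Omega_Y^p$ in degree $-p$. Its differential is contraction with the vector field of $\gamma_s$. Put
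\[
\B_Y=\RR(\mathrm{id}\times\pi)_*\Kos_Y .
\]
This commutes with derived base change in $S$. For a projective variety $X\supseteq\pi(Y)$ with dualising complex $\omega_X^\bullet$, let $\mathbb D=\RR\mathcal Hom(-,\OO_S\boxtimes\omega_X^\bullet)$.

\begin{prop}\label{prop:CM}
Let $S$ be good for $X=\pi(Y)$.
\begin{enumerate}
\item[(i)] $\B_Y$ is a Cohen--Macaulay sheaf of pure dimension $\dim S$, and $\mathbb D\B_Y\cong\B_Y$. It is a module over $\OO_{Z_S(X)}$ without $\OO_S$-torsion.
\item[(ii)] $\B_Y$ has no higher cohomology, and $\Gamma(\B_Y)\cong H_G^*(Y)_S$ compatibly with \eqref{eq:generic}.
\end{enumerate}
\end{prop}
\begin{proof}
(i) The filtration by form degree gives a spectral sequence for $\B_Y$ with $\OO_S\boxtimes\RR^q\pi_*\Omega_Y^p$ in degree $q-p$. By Corollary \ref{cor:towers}, $\B_Y$ lies in degrees $\le0$. The wedge product identifies $\Kos_Y$ with $\mathcal Hom(\Kos_Y,\omega_Y[\dim Y])$, so Grothendieck duality gives $\mathbb D\B_Y\cong\B_Y$.

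The support of $\B_Y$ lies in $Z_S(X)$, which has dimension $\dim S$. The dual of a complex in degrees $\le0$ with such support lies in degrees $\ge0$. Hence both $\B_Y$ and its dual are sheaves, which means that $\B_Y$ is Cohen--Macaulay of pure dimension $\dim S$.

Its associated points are therefore generic points of $Z_S(X)$, and they lie over the generic point of $S$. Over $S^\circ$, the complex $\Kos_Y$ resolves the structure sheaf of the reduced variety $Z_S(Y)$. So the ideal of $Z_S(X)$ annihilates $\B_Y$ at all associated points, and hence everywhere.

(ii) By base change we may take $S=\g_\ell$. Since $H^q(Y,\Omega_Y^p)=0$ for $p\ne q$, the hypercohomology of $\Kos_Y$ is concentrated in degree $0$. It is a filtered algebra $A$ with associated graded $H^*(Y)\otimes\C[S]$. In particular it is free over $\C[S]$, so it embeds in the ring \eqref{eq:generic} for $Y$. The same is true of $H_G^*(Y)_S$. We show that the two subalgebras have the same generators, following \cite{CL}.

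Let $\mathcal V$ be an equivariant vector bundle, with connections $\nabla_i$ on the members of an affine cover. Let $\mathsf L_\gamma$ be the action of $\gamma$ on its sections. The endomorphisms $\mathsf L_\gamma-\nabla_{i,\gamma}$ and the forms $\nabla_i-\nabla_j$ make up, with suitable signs, a \v Cech cocycle of degree $0$ in $\Kos_Y\otimes\mathcal End\,\mathcal V$. The trace of its $k$-th power is an element of $A$. The symbol of this element is a nonzero multiple of $\mathrm{ch}_k(\mathcal V)$, so such elements generate $A$.

At a zero $(\gamma,y)$, this element takes the value $\operatorname{tr}(\gamma^k|\mathcal V_y)$. That is also the value of the equivariant class $k!\,\mathrm{ch}_k(\mathcal V)$. These classes generate $H_G^*(Y)$ over $R$, which finishes the proof.
\end{proof}

\subsection{Medium operators as functions}
For an invariant polynomial $\chi$ and a pair $(\gamma,x)$ with $x=g\cdot o\in\Gr$ and $\Ad_g^{-1}\gamma\in\g(O)$, define
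\begin{equation}\label{eq:residue}
m_\chi(\gamma,x)=\Res_{z=0}\ d\chi(\gamma)\big(dg\,g^{-1}\big).
\end{equation}
Replacing $g$ by $gk$ with $k\in L^+G$ adds the residue of $d\chi(\Ad_g^{-1}\gamma)(dk\,k^{-1})$, which is regular. So $m_\chi$ is well defined. In the same way it is invariant under the diagonal action of $L^+G$.

The pole order of $dg\,g^{-1}$ is bounded on a projective subvariety $X\subset\Gr$. So $m_\chi$ depends only on a finite jet of $\gamma$, and local sections of $LG\to\Gr$ show that it is a regular function on $Z_S(X)$. For $\gamma\in\te(O)$ we find
\[
m_\chi(\gamma,z^\mu)=d\chi(\gamma(0))(\mu).
\]
By Theorem \ref{thm:quoted}(i), the map $\M_S\to\C[Z_S(X)]$ sending $M_i$ to $m_{\chi_i}$ is compatible with \eqref{eq:generic}. It becomes surjective over $S^\circ$, since there the $m_{\chi_i}$ separate the points of each fibre. Moreover, for a tower over $\Gr$ with $S$ good for its image, multiplication by $m_{\chi_i}$ on $\Gamma(\B_Y)=H_G^*(Y)_S$ is the cup product with $M_i$.

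\begin{thm}\label{thm:functions}
If $S$ is good for $\Gr^{\le\lambda}$, then $\M^\lambda_S\cong\C[Z_S(\Gr^{\le\lambda})]$.
\end{thm}
\begin{proof}
Write $Z=Z_S(\Gr^{\le\lambda})$. By goodness, $\C[Z]$ embeds in $\M^\lambda_{S^\circ}$ through \eqref{eq:generic}. Its image contains $\M^\lambda_S$.

Choose a tower $Y$ with image $\Gr^{\le\lambda}$. The homology of $\Gr^{\le\lambda}$ is spanned by classes of subvarieties, so $H^*(\Gr^{\le\lambda})\to H^*(Y)$ is injective. By equivariant formality and the graded Nakayama lemma, $\M^\lambda\to H_G^*(Y)$ is injective with free cokernel.

Let $\varphi\in\C[Z]$. By Proposition \ref{prop:CM}, it acts on $\Gamma(\B_Y)=H_G^*(Y)_S$. The image of $\varphi\cdot1$ in the free module $(H_G^*(Y)/\M^\lambda)_S$ vanishes over $S^\circ$, so it is zero. Hence $\varphi\in\M_S^\lambda$.
\end{proof}

\section{Hecke kernels and Kirillov algebras}\label{sec:local}

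\subsection{Reflexivity}
In this subsection $S=\g_\ell$, and homomorphisms are those of coherent sheaves on $S\times\Fl_P$.

\begin{lem}\label{lem:adjunction}
Let $Q\subset P$, and let $Y$, $Y'$ be towers over $\Fl_P$, $\Fl_Q$, respectively. Then $\Hom(\B_{Y^\uparrow},\B_{Y'})\cong\Hom(\B_Y,\B_{Y'^\downarrow})$ as $\C[S]$-modules.
\end{lem}
\begin{proof}
Let $p$ be the projection, restricted over a stable projective subvariety of $\Fl_P$ containing the images of $Y$ and $Y'$. Then $\B_{Y'^\downarrow}=p_*\B_{Y'}$. Pullback of forms and flat base change give a map $p^*\B_Y\to\B_{Y^\uparrow}$.

Trivialise $p$ locally, and choose \'etale coordinates $y_j$ on the fibre $P/Q$. Let $v_j$ be the derivative of $y_j$ along the vector field of $\gamma$. Locally, $\Kos_{Y^\uparrow}$ is the tensor product of the pullback of $\Kos_Y$ with the Koszul complex of the functions $v_j$. Since $\B_Y$ and $\B_{Y^\uparrow}$ are sheaves, $\B_{Y^\uparrow}$ is the quotient of $p^*\B_Y$ by the $v_j$.

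The $v_j$ vanish on the fixed locus, so they annihilate $\B_{Y'}$ by Proposition \ref{prop:CM}(i). Therefore
\[
\Hom(\B_{Y^\uparrow},\B_{Y'})=\Hom(p^*\B_Y,\B_{Y'})=\Hom(\B_Y,p_*\B_{Y'}).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:reflexive}
For any two towers $Y,Y'$ over the same $\Fl_P$, the $\C[S]$-module $\Hom(\B_Y,\B_{Y'})$ is reflexive.
\end{prop}
\begin{proof}
Self-duality gives $\Hom(\B_Y,\B_{Y'})\cong\Hom(\B_{Y'},\B_Y)$. Together with Lemma \ref{lem:adjunction}, this lets us remove the last move from $Y$ at the cost of applying a move to $Y'$. For $\uparrow$ we use the lemma directly. For $\downarrow$ we exchange the two arguments, use the lemma, and exchange them back. For a translation we apply its inverse.

After finitely many steps and one more exchange, we reach $\Hom(\B_{Y''},\B_{\{o\}})$ for some tower $Y''$ over $\Gr$. Since $\B_{\{o\}}=\OO_{S\times\{o\}}$, this is the dual of the finitely generated $\C[S]$-module $\B_{Y''}|_{S\times\{o\}}$. It is therefore reflexive.
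\end{proof}

\subsection{Full faithfulness}
\begin{prop}\label{prop:ff}
Let $Y,Y'$ be towers over $\Gr$, and $S$ a base which is good for both images. Taking global sections gives an isomorphism
\[
\Hom(\B_Y,\B_{Y'})\cong\Hom_\M\big(H_G^*(Y),H_G^*(Y')\big)_S .
\]
\end{prop}
\begin{proof}
Let $Z$ be the fixed locus of the union of the two images. A homomorphism of sheaves commutes with the functions $m_{\chi_i}$ on $Z$. Since $S$ is flat over $R$, the right-hand side is the module of $\M_S$-linear maps between the modules of sections. So the map is defined, and both sides are torsion-free over $\C[S]$.

Let $U$ be as in \eqref{eq:finite}. Over $U$, a sheaf on $Z$ is the same as a module over the direct image of $\OO_Z$. An $\M$-linear map between torsion-free such modules is $\OO_Z$-linear, because $\M$ generates $\OO_Z$ over $S^\circ$. So our map is an isomorphism over $U$. In particular it is injective.

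If $S=\g_\ell$, the source is reflexive by Proposition \ref{prop:reflexive}, and $S\setminus U$ has codimension at least two. The map is then surjective. For general $S$, surjectivity follows by pulling back homomorphisms along $S\to\g_\ell$.
\end{proof}

\begin{thm}\label{thm:local}
Let $V,V'$ be $\check G$-modules. Let $S$ be a base which is good for $\Gr^{\le\lambda}$ for all their highest weights $\lambda$; for instance, $S=\g_\ell$. There are canonical Cohen--Macaulay sheaves $\K_V,\K_{V'}$ of pure dimension $\dim S$ on the corresponding fixed locus in $S\times\Gr$, such that:
\begin{enumerate}
\item[(i)] over a point of $S^\circ$, the rank of $\K_V$ at the point labelled by $\mu$ is $\dim V_\mu$;
\item[(ii)] $\K_V$ has no higher cohomology, and $\Gamma(\K_V)\cong V\otimes\C[S]$ as $\M_S$-modules;
\item[(iii)] $\Hom(\K_V,\K_{V'})\cong\Kir(V,V')_S$, compatibly with composition;
\item[(iv)] if $V=V^{\lambda_1}\otimes\dots\otimes V^{\lambda_k}$ with all $\lambda_j$ minuscule, then $\K_V\cong\B_Y$ for the convolution variety $Y=\Gr^{\lambda_1}\widetilde\times\cdots\widetilde\times\Gr^{\lambda_k}$.
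\end{enumerate}
For $S=\g_\ell$ the sheaves are $G_\ell$-equivariant, and for other $S$ they are obtained from these by pullback.
\end{thm}
\begin{proof}
Choose a tower $Y$ with image $\Gr^{\le\lambda}$. By the equivariant decomposition theorem \cite{BL} and Theorem \ref{thm:quoted}(ii), the $\M$-module $R\otimes V^\lambda$ is a direct summand of $H_G^*(Y)$. By Proposition \ref{prop:ff}, a projector onto it lifts uniquely to an idempotent of $\B_Y$. Let $\K_{V^\lambda}$ be the image, and put $\K_V=\bigoplus_\lambda\Hom_{\check G}(V^\lambda,V)\otimes\K_{V^\lambda}$.

The Cohen--Macaulay property and (ii) pass to direct summands. Part (i) follows from (ii), because the joint eigenspaces of the $M_i$ over $S^\circ$ are the weight spaces. Part (iii) follows from Proposition \ref{prop:ff} and Theorem \ref{thm:quoted}(iii).

Proposition \ref{prop:ff} also shows that a summand of a sum of sheaves $\B_Y$ is determined, up to unique isomorphism, by its $\M_S$-module of sections. So $\K_V$, with the isomorphism in (ii), does not depend on the choices. For the convolution variety in (iv), geometric Satake \cite{MV} gives $H_G^*(Y)\cong R\otimes V$, and (iv) follows.

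Finally, the projectors are defined over $R$. Their lifts are therefore $G_\ell$-invariant and compatible with base change.
\end{proof}

\section{Lagrangian closures and their mirrors}\label{sec:higgs}

\subsection{Hecke transformations of the Hitchin section}
Put $\X^\lambda=Z_\A(\Gr^{\le\lambda})$. For dominant $\mu\le\lambda$, let $\X_\mu$ be its reduced part over $\Gr^\mu$. A point $(a,g\cdot o)$ of $\X^\lambda$ satisfies $\Ad_g^{-1}\gamma_a\in\g(O)$. So regluing $(E_0,\phi_a)$ at $c$ by $g$ gives a Higgs bundle with Hitchin image $a$. These form a family over $\X^\lambda$.

Scaling the Higgs field corresponds to the action $t\cdot(a,x)=(t\cdot a,\check\rho(t)x)$. The point $x_\mu=(0,z^\mu)$ lies in $\X_\mu$ and is fixed. Its Higgs bundle is, by definition, $\E_\mu$.

\begin{lem}\label{lem:cells}
We have $\X_\mu\subseteq\A\times N(O)z^\mu$. In particular, every point of $\X_\mu$ flows to $x_\mu$ as $t\to0$.
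\end{lem}
\begin{proof}
Consider the projection from $\Gr^\mu$ to the partial flag variety $G\cdot z^\mu$. For $(a,x)\in\X_\mu$, the image of $x$ is a zero of $\gamma_a(0)$. Its limit under $\check\rho(t)$ as $t\to0$ is then a zero of $f$. The regular nilpotent $f$ has only one zero there, namely $z^\mu$. So the image of $x$ lies in the open cell $N\cdot z^\mu$, whose preimage is $N(O)z^\mu$.
\end{proof}

The bundle $\E_\mu$ is induced from a $T$-bundle of degree $(2g_C-2)\check\rho-\mu$. Its Higgs field is a generically regular nilpotent with values in $\mathfrak n^-$. A regular nilpotent lies in a unique parabolic subalgebra of each type, so every invariant parabolic reduction comes from the reduction to $TN^-$. It follows that $\E_\mu$ determines $\mu$, and that
\[
\E_\mu\text{ is stable}\iff\langle\varpi,(2g_C-2)\check\rho-\mu\rangle>0\ \text{ for all fundamental weights }\varpi .
\]
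If $\E_\mu$ is stable, it is simple. Indeed, its automorphisms have finite order, and an element of finite order centralising a regular nilpotent is central.

From now on, assume that $\E_\lambda$ is stable. Then $\E_\mu$ is stable for all dominant $\mu\le\lambda$. The locus in $\X^\lambda$ of stable and simple Higgs bundles is open and $\C^\times$-invariant, so by Lemma \ref{lem:cells} it is everything. We obtain an equivariant morphism
\[
\Phi\colon\X^\lambda\to\MM .
\]
It is proper because $\X^\lambda$ is proper over $\A$.

\begin{prop}\label{prop:embedding}
The map $\Phi$ restricts to isomorphisms $\X_\mu\cong W_\mu^+$. If $\langle\alpha,\lambda\rangle<2g_C-2$ for all roots $\alpha$, then $\Phi$ is a closed immersion.
\end{prop}
\begin{proof}
For a proper morphism, the set of points whose scheme-theoretic fibre is empty or a reduced point is open. The morphism is a closed immersion over that set. If the morphism is $\C^\times$-equivariant and every point of the target has a limit, it suffices to check the fibres over fixed points.

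By Lemma \ref{lem:cells}, $\X_\mu$ is the reduced preimage of $W^+_\mu$, so $\X_\mu\to W_\mu^+$ is proper. The fibre over $\E_\mu$ is complete and $\C^\times$-invariant, and it lies in the affine variety $\A\times N(O)z^\mu$. So it is supported at $x_\mu$.

Let $v$ be a tangent vector to $\X^\lambda$ at $x_\mu$ with $d\Phi(v)=0$. It is tangent to $\{0\}\times\Gr$, and the first-order deformation of $\E_\mu$ that it defines is trivial. Restrict a trivialisation of this deformation to $C\setminus\{c\}$. We see that $v$ is represented by the Laurent expansion of a section
\[
\xi\in\Gamma(C\setminus\{c\},\operatorname{ad}E_0)\qquad\text{with}\qquad[\xi,f]=0 .
\]
In particular $\xi\in\mathfrak n^-(F)$.

Suppose $v$ is tangent to $\X_\mu$. By Lemma \ref{lem:cells} it is also represented by an element of $\mathfrak n(O)$. The tangent space $\g(F)/\Ad_{z^\mu}\g(O)$ is graded by roots, so $v=0$. Thus $\X_\mu\to W_\mu^+$ is a closed immersion. Now $\X_\mu$ is the nonempty zero locus of a section of the tangent bundle of $\Gr^\mu$ on $\A\times\Gr^\mu$. So its dimension is at least $\dim\A=\dim W_\mu^+$, and the immersion is an isomorphism.

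For the second assertion, put $k=\max_\alpha\langle\alpha,\lambda\rangle$. The condition $\Ad_g\g(O)\subseteq z^{-k}\g(O)$ is closed and holds on $\Gr^{\le\lambda}$, so it also holds on tangent vectors. Apply it to $g=(1+\varepsilon\xi)z^\mu$, where $\varepsilon^2=0$, and to the elements of $\te$. We find that $\xi$ has a pole of order at most $k$. So $\xi$ is a global section of $\bigoplus_{j\ge1}\g_{-j}\otimes K_C^{-j}(kc)$. These line bundles have negative degree if $k<2g_C-2$, and then $\xi=0$.
\end{proof}

\begin{lem}\label{lem:curve}
Let $\mu<\nu\le\lambda$ be dominant, with no dominant coweight strictly between $\mu$ and $\nu$. Then there is a point of $\X_\nu$ over $0\in\A$ which flows to $x_\mu$ as $t\to\infty$.
\end{lem}
\begin{proof}
The affine variety $A=\Sigma_-^\mu\cap\Gr^{\le\nu}$ has positive dimension. Since $N^-(O)$ fixes $z^\mu$, every point of $A$ has the form $uz^\mu$ with $u\in N^-(\C[z^{-1}])$ and $u(\infty)=1$. So loop rotation contracts $A$ to $z^\mu$.

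The group $\exp(\C f)$ acts on $A$ and commutes with loop rotation. It has a fixed point on the nonempty projective variety $(A\setminus\{z^\mu\})/\C^\times$. Since the additive group acts trivially on $\C^\times$, it fixes a point $x\ne z^\mu$ of $A$.

Then $(0,x)\in\X_{\nu'}$ for some dominant $\nu'\le\nu$. The point $z^\mu$ lies in the closure of the $\check\rho$-orbit of $x$, so $\mu\le\nu'$. Also $x\in\Sigma_+^{\nu'}$ by Lemma \ref{lem:cells}, and $\Sigma_+^\mu\cap\Sigma_-^\mu=\{z^\mu\}$, so $\nu'\ne\mu$. Hence $\nu'=\nu$.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{thm}\label{thm:closure}
The base $\A$ is good for $\Gr^{\le\lambda}$, and the assertions of Theorem \ref{A} hold. The isomorphism $\M^\lambda_\A\cong\C[\X^\lambda]$ sends $M_i$ to the residue \eqref{eq:residue}.
\end{thm}
\begin{proof}
By Proposition \ref{prop:embedding}, $\Phi$ is proper and injective, hence finite. Its image is the closed set $\bigsqcup_{\mu\le\lambda}W_\mu^+$. Conversely, suppose a closed union of upward flows contains $W_\nu^+$ for some $\nu\le\lambda$. By Lemma \ref{lem:curve} it contains $\E_\mu$, and hence $W_\mu^+$, for each dominant $\mu$ immediately below $\nu$. By induction, the image of $\Phi$ is $\LL_\lambda$. This proves (i).

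Each $\X_\mu\cong W_\mu^+$ is irreducible, and it has points over $\A^\circ$, labelled by the Weyl orbit of $\mu$. So $\A$ is good, and (ii) follows from Theorem \ref{thm:functions} and equivariant formality.

The first statement of (iii) follows from (ii) and \eqref{eq:finite}. If $\lambda$ is minuscule, then $\X^\lambda\cong W_\lambda^+$ is affine. Otherwise, the orbit closure given by Lemma \ref{lem:curve} is a complete curve in $\X^\lambda$, which is contracted by the affinisation.
\end{proof}

\begin{thm}\label{thm:mirror}
For a stable $\check G$-module $V$, let $\K_V$ be the sheaf of Theorem \ref{thm:local} for the base $\A$. The sheaves $\F_V=\Phi_*\K_V$ have the properties listed in Theorem \ref{B}.
\end{thm}
\begin{proof}
Let $\X$ be the union of the $\X^\lambda$ over the highest weights of $V$ and $V'$. The map $\Phi\colon\X\to\MM$ is finite and injective, so $\F_V$ is Cohen--Macaulay. Every dominant $\mu\le\lambda$ is a weight of $V^\lambda$. Hence (i) and (ii) follow from Theorem \ref{thm:local} and Proposition \ref{prop:embedding}.

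Over $\A^\circ$ the variety $\X$ is \'etale, so $\Phi$ is a closed immersion there. A homomorphism $\F_V\to\F_{V'}$ is therefore linear over $\Phi_*\OO_\X$ above $\A^\circ$. Since $\F_{V'}$ has no $\OO_\A$-torsion, it is so everywhere. Thus $\Hom(\F_V,\F_{V'})=\Hom(\K_V,\K_{V'})$, and (iii) follows from Theorem \ref{thm:local}(iii).
\end{proof}

\begin{expl}\label{ex}
Let $G=\mathrm{PGL}_2$, $\lambda=\check\alpha$ and $g_C\ge3$, so that $V^\lambda=\Sym^2\C^2$. With $\chi=\alpha^2/4$, Theorem \ref{A} gives $\LL_\lambda=W_\lambda^+\sqcup W_0^+$ and
\[
\C[\LL_\lambda]=\C[\A][M]/(M^3-4\chi M).
\]
We claim that $\F_{V^\lambda}$ is the structure sheaf of $\LL_\lambda$, in agreement with \cite[\S8.2]{HH}.

The convolution variety $Y=\mathbb P^1\widetilde\times\mathbb P^1$ is the minimal resolution of the quadric cone $\Gr^{\le\lambda}$. We have $\B_Y=\K_{V^\lambda}\oplus\OO_{\A\times\{o\}}$, with the section $1$ in the first summand. A calculation on $T^*\mathbb P^1$ shows that $\RR^1\pi_*\Omega_Y^1$ is the skyscraper $\C_o$, and $\RR^2\pi_*=0$. By the spectral sequence in Proposition \ref{prop:CM}, the sheaf $\B_Y/\OO\cdot1$ is a quotient of $\OO_{\A\times\{o\}}$. It also has $\OO_{\A\times\{o\}}$ as a summand. So $1$ generates $\K_{V^\lambda}$, which proves the claim.
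\end{expl}

\subsection{Automorphisms}
Let $\theta$ be an automorphism of $G$ preserving the pinning used in \S\ref{subsec:higgs}, and let $\zeta\in\C^\times$. They define an automorphism $(E,\phi)\mapsto(\theta(E),\zeta\theta(\phi))$ of $\MM$. For minuscule $\lambda$ and $\zeta=\pm1$, its relation to medium algebras is the subject of \cite[Thm.\,6.1]{El}.

\begin{cor}
Suppose that $\E_\lambda$ is stable and $\theta(\lambda)=\lambda$. The above automorphism preserves $\LL_\lambda$ and lifts to $\X^\lambda$. Pullback of functions preserves $\M^\lambda\subset\C[\X^\lambda]$, where it is given, for $\chi$ homogeneous of degree $d$, by
\[
\chi\mapsto\zeta^d\,\chi\circ\theta,\qquad m_\chi\mapsto\zeta^{d-1}m_{\chi\circ\theta}.
\]
This is the automorphism $\iota_{a^{-1},\zeta}$ of \cite[\S3.4]{El}, where $a$ is the outer class of $\theta$.
\end{cor}
\begin{proof}
The lift is $(\gamma,x)\mapsto(\zeta\Ad_{\check\rho(\zeta)}\theta(\gamma),\ \check\rho(\zeta)\theta(x))$. The function \eqref{eq:residue} is invariant under conjugation and homogeneous of degree $d-1$ in $\gamma$. This gives the formulas, which are those defining $\iota_{a^{-1},\zeta}$ on the generators of $\M^\lambda$.
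\end{proof}

\end{document}
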